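\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\kk{\mathbf{k}}
\newcommand\cK{\mathcal{K}}
\newcommand\cG{\mathcal{G}}
\newcommand\cF{\mathcal{F}}
\newcommand\cS{\mathcal{S}}
\newcommand\cW{\mathcal{W}}
\newcommand\cH{\mathcal{H}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fn{\mathfrak{n}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
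\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Non-equivalent Embeddings of the Affine Line into $\mathrm{SL}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct uncountably many closed embeddings of the complex affine line into the quadric $\mathrm{SL}_2$, no two of which differ by an algebraic automorphism. This answers a question of Blanc and van Santen. Moreover, no finite-dimensional family contains all such embeddings up to equivalence. The proof rests on a Reidemeister torsion for the de Rham complex, twisted by a non-abelian torsor built from Milnor $K$-theory, and on a computation in the free Lie algebra on two generators.
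\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All ground fields in this text are algebraically closed of characteristic zero. Two closed embeddings $X\hookrightarrow Y$, or two closed subvarieties of $Y$, are called \emph{equivalent} if an automorphism of the variety $Y$ carries one to the other. A \emph{line} in $Y$ is a closed curve isomorphic to $\A^1$.

\medskip

The Embedding Problem of Kraft \cite{Kraft} asks whether all closed embeddings $\A^m\hookrightarrow\A^n$ are equivalent. They are if $(m,n)=(1,2)$ \cite{AM,Suzuki} or if $n\ge 2m+2$ \cite{Kaliman,Srinivas}, whereas counterexamples with $m=n-1\ge 3$ were recently given in \cite{OpenAI}.

The same problem has been studied for quadrics and for algebraic groups. Blanc and van Santen \cite{BvS} found infinitely many non-equivalent lines in the smooth quadric surface $xy=z(z+1)$, and infinitely many non-equivalent planes in $\SL_2$. In the opposite direction, Feller and van Santen \cite{FvS} proved that all closed embeddings of $\A^1$ into a connected complex linear algebraic group are equivalent, unless perhaps the underlying variety is the product of a torus with $\A^3$, $\SL_2$ or $\PSL_2$. The case of $\A^3$ is a problem of Abhyankar, which we do not discuss here. The two other cases lead to the following question, raised in \cite{Stampfli} and \cite{BvS}.

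\begin{center}
\textbf{Question.} \emph{Are all closed embeddings $\A^1_\C\hookrightarrow\SL_2$ equivalent?}
\end{center}

Over the real numbers, a trefoil knot gives a counterexample \cite{BvS}. Over $\C$, however, all these embeddings are equivalent under holomorphic automorphisms \cite{Stampfli}, so no invariant of the underlying pair of complex manifolds can separate them. We show that the answer is nevertheless negative. By the \emph{standard line} we mean the group of unipotent lower triangular matrices.

\begin{theorem}\label{Thm:Main}
Over $\C$, there is a family of lines $L_i\subset\SL_2$, indexed by a set of the cardinality of the continuum, which are pairwise non-equivalent and not equivalent to the standard line. For each $n\ge 0$, the subvarieties $L_i\times\A^n\subset\SL_2\times\A^n$ are still pairwise non-equivalent.
\end{theorem}

In fact, the equivalence classes of lines depend on arbitrarily many parameters.

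\begin{theorem}\label{Thm:Moduli}
Let $r\ge 1$ and let $\kk$ be an algebraically closed field of transcendence degree at least $46r$ over $\Q$. There is a line in $\SL_2$ over $\kk$ that is not equivalent to any line defined over a subfield of transcendence degree less than $r$.
\end{theorem}

Combined with \cite{FvS}, Theorem~\ref{Thm:Main} settles the problem for all non-solvable groups.

\begin{theorem}\label{Thm:Groups}
Let $G$ be a connected non-solvable complex linear algebraic group. All closed embeddings $\A^1\hookrightarrow G$ are equivalent if and only if the variety $G$ is not the product of a torus with $\SL_2$ or $\PSL_2$. For $G$ semisimple, this happens if and only if $G$ has rank at least $2$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The members of an algebraic family over a complex variety are defined over fields of bounded transcendence degree. By Theorem~\ref{Thm:Moduli}, no such family meets all equivalence classes of lines in $\SL_2$.
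\item The proofs use no information on the structure of the automorphism group of $\SL_2$.
\item The method needs transcendental parameters. It gives no information on lines defined over $\overline\Q$, such as the complexified trefoil of \cite{BvS}.
\end{enumerate}
\end{remark}

Here is the plan of the proof. Let $L\subset\SL_2$ be a line over a field $K$, let $V$ be its complement, and let $k\subset K$ be a subfield. The variety $V$ has the cohomology of a wedge of two $3$-spheres. It carries a torsor whose transition functions are exponentials of Lie polynomials in two letters $x,y$, with coefficients in Milnor $K$-theory. The letter $x$ corresponds to a meridian of $L$, and $y$ to the generator of $H_3(\SL_2)$. This torsor is trivial on the members of a Zariski covering, which can therefore take the role played by a cell decomposition in topology. We obtain a Reidemeister torsion, which is a sum of cyclic words in $x,y$ with coefficients in the de Rham cohomology of $K/k$ (Sections~\ref{Sec:Torsion} and~\ref{Sec:Torsors}).

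The torsion depends on the choice of the torsor, and need not vanish even for the standard line. But if $L$ is equivalent to a line defined over $k$, it is the logarithmic Jacobian of a substitution that fixes $x$. On the other hand, it can be computed from the nodes of a plane projection of $L$ (Section~\ref{Sec:Nodal}). In Section~\ref{Sec:Div} we find a combination of cyclic words, with three letters $x$ and twenty letters $y$, that is not the divergence of an infinitesimal substitution fixing $x$. In Section~\ref{Sec:Proofs} we construct lines whose torsion contains it.

\medskip

Several ingredients come from earlier work. Wendt and Wittich \cite{WW} proposed to study lines in $\A^3$ through $K_2$-coverings of their complements. Frolov and Dorofeev \cite{FD} showed that the resulting Alexander module always vanishes over $\C$. To do so, they describe non-abelian torsors by equations at the nodes of a projection, and the first step of the proof of Proposition~\ref{Prop:Nodal} is close to this. Fedorov \cite{Fedorov} obtained non-equivalent embeddings of non-rational curves into $\A^3$ from higher Chow groups. Our torsion follows the pattern of Whitehead torsion \cite{Milnor}, with traces in the spirit of Tate \cite{Tate}. Its leading term is modelled on the wheel classes of spaces of high-dimensional knots (see \cite{Watanabe}). The use of differential forms to produce unbounded moduli goes back to Mumford \cite{Mumford}.

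\section{Torsion of complexes}\label{Sec:Torsion}
In Sections~\ref{Sec:Torsion}--\ref{Sec:Nodal} we fix algebraically closed fields $k\subset K$ of finite transcendence degree over $\Q$, and write $\Lambda=\Omega^*_{K/k}$ for the de Rham algebra. Unadorned tensor products are taken over $\Q$, and commutators are graded.

Let $R=\Q\langle x,y\rangle$ be the free associative algebra and let $\fl=\bigoplus\fl_j\subset R$ be the free Lie algebra, graded by the length $j$ of words. Let $\tr\colon R\to R_\natural=R/[R,R]$ be the projection onto the space of cyclic words. Each $f\in R$ without constant term can be written uniquely as
\[f=(\delta_xf)\,x+(\delta_yf)\,y.\]
We give a word of length $j$ the degree $-2j$, and consider the differential graded algebra $A=\Lambda\otimes R$. Let $\fn$ be the kernel of the projection $A\to K$, and let $E$ be the derivation of $A$ that multiplies each word by its length. Torsions will lie in
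\[\cH=\bigoplus_{j\ge 2}(\Lambda^{2j}/d\Lambda^{2j-1})\otimes R_{\natural,j}.\]
Words of length $0$ and $1$ are thus discarded. In particular, \emph{the trace of a Lie element is zero in $\cH$}, and $E$ acts bijectively on $\cH$.

\subsection{Traces}
\begin{definition}
A \emph{complex} is a right differential graded $A$-module $(M,D)$ that has a homogeneous basis, possibly infinite, with bounded degrees, and such that $\overline M=M/M\fn$ has finite-dimensional cohomology over $K$. It is \emph{acyclic} if $\overline M$ is. An \emph{equivalence} is a morphism whose cone is acyclic.

A \emph{decomposition} of $M$ is a direct sum of graded modules $M=\bigoplus_{i\in I}M_i$, indexed by a finite partially ordered set, with the following properties. The differential is \emph{triangular}, i.e.~$DM_i\subset\bigoplus_{j\ge i}M_j$, and its diagonal entries make each $M_i$ a complex. The $M_i$ are the \emph{pieces} of $M$.
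\end{definition}

An $A$-linear map has \emph{finite rank} if its image lies in a finitely generated submodule. An endomorphism $T$ of finite rank has a supertrace $\str T\in\Lambda\otimes R_\natural$, and $\str[D,T]=d\str T$.

\begin{lemma}\label{Lem:Homotopy}
Let $M$ be a complex with a decomposition. There is a triangular $A$-linear map $s$ of degree $-1$ such that $e=1-[D,s]$ has finite rank. If all pieces are acyclic, one can take $e=0$.
\end{lemma}
\begin{proof}
Each $\overline{M_i}$ has a basis formed by finitely many cocycles $h_\mu$ representing its cohomology, by elements $u_\nu$, and by the differentials of the $u_\nu$. We lift $h_\mu$ and $u_\nu$ to $M_i$. The degrees occurring in $\fn^j$ tend to $-\infty$ with $j$, so Nakayama's lemma applies. It shows that the elements $h_\mu,u_\nu,Du_\nu$ form a basis of $M$, obtained by a triangular change of basis. We set $s(Du_\nu)=u_\nu$ and $s(u_\nu)=s(h_\mu)=0$. Then $e$ kills all $u_\nu$ and $Du_\nu$.
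\end{proof}

In particular, every equivalence is a homotopy equivalence.

Let $T$ be an $A$-linear endomorphism of degree $0$ such that $[D,T]$ has finite rank. Then $T=T_0+[D,Ts]$, where $T_0=Te-[D,T]s$ has finite rank. We define
\[\Tr T=\str T_0\in\cH.\]
Any other expression $T=T_0+[D,h]$ with $T_0$ of finite rank gives the same value. Indeed, if $[D,h]$ has finite rank, then it is equal to $[D,he+[D,h]s]$, so its supertrace is exact. If $T$ is triangular, the formula for $T_0$ shows that $\Tr T$ is the sum of the traces of its diagonal entries.

\subsection{Simple structures}
A \emph{connection} on a complex $M$ is an additive map $\nabla\colon M\to M$ of degree $0$ with $\nabla(ma)=\nabla(m)a+mE(a)$ for $a\in A$. The map $[D,\nabla]$ is $A$-linear. We call $\nabla$ \emph{closed} if $[D,\nabla]=0$, and \emph{admissible} if $[D,\nabla]$ has finite rank.

\begin{definition}
A \emph{simple structure} on $M$ is a class of admissible connections, where $\nabla$ and $\nabla'$ are identified if $\Tr(\nabla-\nabla')=0$.
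\end{definition}

We use three sources of simple structures.
\begin{itemize}
\item A finite basis defines the connection that kills the basis vectors.
\item If $M=C\otimes R$, where $C$ is a differential graded $\Lambda$-module, we take the closed connection $1\otimes E$.
\item Given a decomposition and admissible connections $\nabla_i$ on the pieces, we take a triangular admissible connection with diagonal entries $\nabla_i$.
\end{itemize}
In the last case such a connection exists. If $\phi$ is the off-diagonal part of $[D,\bigoplus\nabla_i]$, then $[D,\phi]$ has finite rank, so $\bigoplus\nabla_i+\phi s$ is admissible. By additivity of $\Tr$, the class depends only on the classes of the $\nabla_i$. It does not change if we refine the order or if we group the pieces in several stages. In particular, the cone of a morphism between complexes with simple structures has a simple structure.

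Let $M$ be acyclic, with simple structure $\nabla$, and write $1=[D,s]$. The connection $\nabla^c=\nabla+[D,\nabla]s$ is closed. Two closed connections differ by a map $[D,h]$, which has trace zero. Hence the \emph{torsion}
\[\tau(M)=\Tr(\nabla-\nabla^c)\in\cH\]
can be computed with any closed connection $\nabla^c$. The torsion $\tau(f)$ of an equivalence $f$ is that of its cone, and $f$ is called \emph{simple} if $\tau(f)=0$.

For closed elements $a_1,a_2\in A$ of degree $-2$, let $N(a_1,a_2)$ be the complex with basis $e_0,e_1,e_2$, of degrees $0,3,3$, given by
\[De_0=e_1a_1+e_2a_2,\qquad De_1=De_2=0.\]

\begin{lemma}\label{Lem:Torsion}\leavevmode
\begin{enumerate}
\item\label{T:Add} If a triangular morphism $f$ induces equivalences $f_i$ on the pieces, then $\tau(f)=\sum\tau(f_i)$.
\item\label{T:Closed} An equivalence is simple if it commutes with closed connections that represent the simple structures.
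\item\label{T:Matrix} An isomorphism between complexes with finite bases, with matrix $J$, has torsion $\pm\str(J^{-1}E(J))$. If $J-1$ is nilpotent, this is $\pm E(\str\log J)$.
\item\label{T:Comp} Homotopic equivalences have the same torsion, and $\tau(gf)=\tau(g)+\tau(f)$.
\item\label{T:Rigid} Every equivalence from $N(x,y)$ to itself is simple.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{T:Add}: The cone of $f$ has a decomposition whose pieces are the cones of the $f_i$. By Lemma~\ref{Lem:Homotopy}, both $\nabla$ and $\nabla^c$ can be chosen triangular.

\eqref{T:Closed}: The sum of the two connections is a closed connection on the cone.

\eqref{T:Matrix}: We compute $\nabla^c$ with the contraction $s$ of the cone given by $J^{-1}$. The same computation shows that $\pm\mathrm{id}$ is simple on every complex.

\eqref{T:Comp}: A triangular isomorphism that is the identity on the pieces preserves simple structures. A homotopy gives such an isomorphism between the cones, whence the first claim. For $f\colon M\to M'$ and $g\colon M'\to M''$, let $Z$ be the cone of
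\[M\oplus M'\to M'\oplus M'',\qquad (m,m')\mapsto(fm-m',gm').\]
It contains the cone of $f$, and the quotient is the cone of $g$, so $\tau(Z)=\tau(f)+\tau(g)$. The triangular isomorphisms $(m,m')\mapsto(m,m'-fm)$ and $(m',m'')\mapsto(m',m''+gm')$ identify $Z$ with the sum of the cones of $gf$ and of $-\mathrm{id}$.

\eqref{T:Rigid}: Write $N=N(x,y)$. The kernel of $A\to\Lambda$ is the free left module on $x,y$, so $\Hom_A(N,A)$ is a resolution of $\Lambda$. Thus $\Hom_A(N,N)$ is quasi-isomorphic to $N\otimes_A\Lambda=\Lambda\oplus\Lambda[-3]^2$, whose cohomology in degree $0$ is $k$. Every self-equivalence is therefore homotopic to a scalar, and we apply \eqref{T:Matrix} and \eqref{T:Comp}.
\end{proof}

\section{Torsors on the complement of a line}\label{Sec:Torsors}
\subsection{Twisted de Rham complexes}
On a smooth variety, we denote by $\cK_*$ the Zariski sheaf of unramified Milnor $K$-groups, tensored with $\Q$. It is a sheaf of graded commutative rings. We use the following facts from \cite{Rost}: the sheaf $\cK_*$ is resolved by its Gersten complex, its cohomology is invariant under affine bundles, and there is a Gysin sequence for each smooth closed subvariety.

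For a smooth $K$-variety $Z$, we write $\Omega_Z=\Omega^*_{Z/k}$ for the de Rham complex \emph{over $k$}. The map $d\log\colon\cK_*\to\Omega_Z$ is a ring homomorphism with values in closed forms. We usually omit it from the notation.

Let $s_1,s_2$ be regular parameters at a point of codimension $2$ with residue field $K'$, possibly defined only in the henselisation. A class that is unramified outside $s_1s_2=0$ has a \emph{specialisation} in the exterior algebra $\cK_*(K')[\sigma_1,\sigma_2]$. Specialisation is a ring homomorphism that sends $\{s_i\}$ to $\sigma_i$ and turns the residue along $s_i=0$ into the left derivative with respect to $\sigma_i$. The same holds in codimension $1$, with one variable $\sigma$. Logarithmic forms have analogous specialisations, given by restriction, which are compatible with $d\log$.

We consider the sheaf of nilpotent groups
\[\cG=\exp\Big(\bigoplus_{1\le j\le m}\cK_{2j}\otimes\fl_j\Big).\]
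Here words of length greater than $m$ are set to zero, and $m$ is a fixed integer larger than the dimension over $k$ of every variety that occurs. The sheaf $\cG$ then acts on $\Omega_Z\otimes R$ by left multiplication, commuting with the differential and with the right action of $A$.

A \emph{coefficient sheaf} on $Z$ is a bounded quasi-coherent differential graded $\Omega_Z$-module $\cF$ such that $\cF(U)\otimes R$ is a complex for each affine open $U$. The sheaf $\Omega_Z$ is an example. Indeed, $\Omega_Z(U)$ is free over $\Lambda$ and reduces to the de Rham complex of $U$ over $K$, which has finite-dimensional cohomology. Further examples are the logarithmic complexes of normal crossing divisors, which compute the de Rham cohomology of the complement \cite[II.3]{Deligne}, and direct images of these sheaves under affine morphisms.

Let $P$ be a $\cG$-torsor on $Z$ for the Zariski topology, and let $\cF^P$ be the twist of $\cF\otimes R$ by $P$. We choose a finite affine covering $(U_i)$ and trivialisations of $P$ on it. The alternating \v{C}ech complex $C(Z,\cF^P)$ has a decomposition with pieces $\cF(U_I)\otimes R$, where the $U_I$ are the intersections of the $U_i$. (Shifts of degree are omitted from now on.) It thus has a simple structure. We write $C(Z,P)=C(Z,\Omega_Z^P)$.

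\begin{lemma}\label{Lem:Cech}\leavevmode
\begin{enumerate}
\item The simple structure of $C(Z,\cF^P)$ does not depend on the trivialisations.
\item A refinement of the covering induces a simple equivalence.
\item A morphism of coefficient sheaves that induces an equivalence on each affine open subset induces a simple equivalence of the twisted \v{C}ech complexes.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): A change of trivialisation by $g\in\cG(U_I)$ changes the connection on $\cF(U_I)\otimes R$ by left multiplication with $g^{-1}E(g)$. This is a sum of terms $\beta\otimes\ell$, where $\beta$ is a closed form and $\ell\in\fl$. The map $s$ of Lemma~\ref{Lem:Homotopy} can be chosen of the form $s'\otimes 1$. The trace of $\beta\otimes\ell$ is then a multiple of $\tr\ell$, which is zero in $\cH$.

(2): Let us add one open set $U_0$ to a covering. The kernel of the projection from the new \v{C}ech complex to the old one is an augmented \v{C}ech complex of the affine variety $U_0$, so it is acyclic. A trivialisation on $U_0$ gives a closed connection on it, which represents its simple structure by (1). The projection is therefore simple. If $\mathfrak U'$ refines $\mathfrak U$, the refinement map factors through the complex of $\mathfrak U\sqcup\mathfrak U'$, as a section of one projection followed by the other projection.

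(3): This follows from Lemma~\ref{Lem:Torsion}\eqref{T:Add} and \eqref{T:Closed}.
\end{proof}

\subsection{Lines defined over the small field}
\begin{lemma}\label{Lem:Constant}
Let $M$ be a complex over $k\otimes R$, with a decomposition whose pieces are $C_i\otimes R$, where the $C_i$ are complexes of $k$-vector spaces. Assume that the cohomology of $\overline M$ is $k\oplus k^2[-3]$. There are linear forms $\ell_1,\ell_2\in kx+ky$ such that, for every morphism of differential graded $k$-algebras $\gamma\colon k\otimes R\to A$, the complex $M\otimes_\gamma A$ is simply equivalent to $N(\gamma(\ell_1),\gamma(\ell_2))$.
\end{lemma}
\begin{proof}
We choose the elements $h_\mu,u_\nu$ of Lemma~\ref{Lem:Homotopy} in the $C_i$, and divide $M$ by the subcomplex spanned by all $u_\nu,Du_\nu$. The quotient $M'$ has the finite basis $(h_\mu)$. After applying $\otimes_\gamma A$, the quotient map is simple by Lemma~\ref{Lem:Torsion}\eqref{T:Add} and \eqref{T:Closed}.

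Next we choose in the same way a basis $e_0,e_1,e_2,u'_\nu,Du'_\nu$ of $M'$, ignoring the decomposition. As $k\otimes R$ lives in degrees $\le 0$ and equals $k$ in degree $0$, the change of basis is block triangular, with diagonal blocks defined over $k$. This remains true after applying $\gamma$, so the simple structure is unchanged (Lemma~\ref{Lem:Torsion}\eqref{T:Matrix}). We divide by all $u'_\nu,Du'_\nu$, which is again simple. For degree reasons, the differential that remains is $De_0=e_1\ell_1+e_2\ell_2$ with $\ell_1,\ell_2$ linear.
\end{proof}

If $\ell_1,\ell_2$ are linearly independent, a constant change of $e_1,e_2$ replaces them with $x,y$.

Let $B=\A^2\setminus\{0\}$, with coordinates $p,q$, and let $\pi\colon\SL_2\to B$ be the projection onto the first row. It is a torsor under the additive group. Let $L\subset\SL_2$ be a line and let $V=(\SL_2\setminus L)\times\A^n$. The Gysin sequences of $\{0\}\subset\A^2$ and $L\subset\SL_2$ give
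\begin{equation}\label{Eq:Cohom}
H^1(V,\cK_2)\simeq\Q^2,\quad H^1(V,\cK_j)=H^1(V,\cK_2)\otimes\cK_{j-2}(K),\quad H^2(V,\cK_j)=0.
\end{equation}
A basis of $H^1(V,\cK_2)$ is formed by the class of the cocycle $\{p,q\}$ and by any class with non-zero residue along $L\times\A^n$. The same sequences in de Rham cohomology show that $H^*_{\mathrm{dR}}(V/K)=K\oplus K^2[-3]$, and that $d\log$ maps this basis to a basis of $H^3_{\mathrm{dR}}(V/K)$.

Let $O^\circ$ be the punctured spectrum of the local ring of $\SL_2\times\A^n$ at the generic point of $L\times\A^n$. For any regular parameters $s_1,s_2$, the cocycle $\{s_1,s_2\}$ generates $H^1(O^\circ,\cK_2)\simeq\Q$.

\begin{definition}
A $\cG$-torsor $P$ on $V$ is \emph{adapted} if the following hold.
\begin{enumerate}
\item Its abelianisation is $\alpha x+\beta y$, where $(\alpha,\beta)$ is a basis of $H^1(V,\cK_2)$.
\item Its restriction to $O^\circ$ is induced from a non-trivial $\cK_2$-torsor by the homomorphism $c\mapsto\exp(cx)$.
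\end{enumerate}
\end{definition}

This notion depends only on the pair $(\SL_2\times\A^n,L\times\A^n)$ up to isomorphism.

\begin{proposition}\label{Prop:Constant}
Assume that $L$ is defined over $k$, and let $P$ be an adapted torsor on the $K$-variety $V$. Then $C(V,P)$ is simply equivalent to $N(x,y+f)$ for some
\[f\in\bigoplus_{j\ge 3}\cK_{2j-2}(K)\otimes\fl_j.\]
\end{proposition}
\begin{proof}
By a \emph{substitution} we mean an automorphism $\gamma$ of $\cG$ given by $x\mapsto x+f_1$, $y\mapsto y+f_2$, where $f_1,f_2\in\bigoplus_{j\ge 2}\cK_{2j-2}(K)\otimes\fl_j$. The group $\cG$ is an iterated central extension of the sheaves $\cK_{2j}\otimes\fl_j$. By \eqref{Eq:Cohom}, applied over $k$, there is a torsor $P_1$ defined over $k$ with the same abelianisation $\alpha x+\beta y$ as $P$.

For any such $P_1$, we have $P\simeq\gamma P_1$ for some substitution $\gamma$. Indeed, suppose that this holds modulo words of length $\ge j$. In length $j$ the two torsors differ by a class of $H^1(V,\cK_{2j})\otimes\fl_j$, which is of the form $\alpha c_1+\beta c_2$ by \eqref{Eq:Cohom}. It suffices to add $c_1$ to $\gamma(x)$ and $c_2$ to $\gamma(y)$.

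We now arrange that $\gamma(x)=x$. Choose parameters $s_1,s_2$ defined over $k$. By the Gersten resolution, $H^1(-,\cK_*)$ vanishes on the two open subsets $s_i\neq 0$ of $O^\circ$. Every $\cG$-torsor $Q$ on $O^\circ$ is thus given by one transition function. We specialise it, and then apply a specialisation homomorphism $\cK_*(K(L\times\A^n))\to\cK_*(K)$ defined over $k$. The result is an element $g(\sigma_1,\sigma_2)$ with coefficients in $\cK_*(K)[\sigma_1,\sigma_2]$. Define the Lie element $\mu(Q)$ by
\[g(\sigma_1,\sigma_2)=g(\sigma_1,0)\,g(0,0)^{-1}\,\big(1+\sigma_1\sigma_2\,\mu(Q)\big)\,g(0,\sigma_2).\]
A change of trivialisations replaces $g$ with $g_1(\sigma_1)\,g\,g_2(\sigma_2)$, which conjugates $\mu(Q)$ by $g_1(0)$. So $\mu(Q)$ is well defined up to conjugation by $\cG(K)$, and $\mu(\gamma Q)=\gamma(\mu(Q))$.

As $P$ is adapted, we have $\mu(P)=cx$ with $c\in\Q^*$. The element $\mu(P_1)$ is defined over $k$ and equals $cx$ modulo longer words. After applying to $P_1$ a substitution defined over $k$, we may assume that $\mu(P_1)=cx$. Then $\gamma(x)$ is conjugate to $x$. Composing $\gamma$ with a conjugation does not change the isomorphism class of $\gamma P_1$, so we may assume that $\gamma(x)=x$. A further conjugation by $\exp(c'x)$, with $c'\in\cK_2(K)$, removes the term $[x,y]$ from $\gamma(y)$. We obtain $\gamma(y)=y+f$ with $f$ as in the statement.

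Let $M$ be the twisted \v{C}ech complex of $P_1$ over $k$. For an affine $k$-variety $U$ we have $\Omega^*_{U_K/k}=\Omega^*_{U/k}\otimes_k\Lambda$. Hence $C(V,\gamma P_1)=M\otimes_\gamma A$, and Lemma~\ref{Lem:Constant} applies. The forms $\ell_1,\ell_2$ are independent, because $De_0$ is, up to sign, the de Rham class of $\alpha x+\beta y$.
\end{proof}

\section{The torsion of a line with a nodal projection}\label{Sec:Nodal}
\subsection{The matrix of a projection}
In this section, $L\subset\SL_2$ is a line over $K$ with coordinate $t$, and $V=\SL_2\setminus L$. We assume that $L$ is \emph{nodal}, in the following sense. The map $\rho=\pi|_L=(p(t),q(t))$ is an immersion, birational onto a curve $\Gamma\subset B$. The singular points of $\Gamma$ are ordinary nodes that do not lie on $p=0$. Finally, $\rho(0)=(1,0)$ is a smooth point of $\Gamma$.

Let $S\subset K^*$ be the preimage of the set of nodes, and let $a\mapsto\bar a$ be the involution of $S$ that exchanges the two branches of each node. Since $\Gamma$ is affine, we can identify $F=\pi^{-1}(\Gamma)$ with $\Gamma\times\A^1$. If $z$ is the coordinate on the second factor, then $L$ is given by $z=h(t)$, where $h$ is a polynomial with $h(a)\ne h(\bar a)$. For $a\ne b$ in $S$, we set
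\begin{gather*}
\eps_a=\eps_{\bar a}=\{h(a)-h(\bar a)\},\qquad
\lambda_{ab}=\{1-a/b\},\qquad
\lambda_{aa}=-\{a\det(\rho'(\bar a),\rho'(a))\},\\
\kappa_a=\sum_{p(\zeta)=0}\Big\{\frac{\bar a-\zeta}{a-\zeta},\,q(\zeta)\Big\},\qquad H_a=\exp(\kappa_ay).
\end{gather*}
The roots $\zeta$ are counted with multiplicity. Note that $H_{\bar a}=H_a^{-1}$.

These symbols have the following meaning. Let $P_0$ be the torsor on $B$ with sections $e_p$ over $p\neq 0$ and $e_q=e_p\exp(\{p,q\}y)$ over $q\ne 0$. Then
\[e(t)=e_p\exp\Big(\sum_\zeta\{1-t/\zeta,q(\zeta)\}\,y\Big)\]
extends to a trivialisation of $\rho^*P_0$, with $e(0)=e_p$ and $e(\bar a)=e(a)H_a$. We always use this frame along $L$.

Next, we normalise the local equations of the branches of $\Gamma$ by requiring that their differentials be $p'dq-q'dp$ along the branch. This fixes the variable $\sigma$ of specialisation along $F$, and the variables $\sigma_a,\sigma_{\bar a}$ of the two branches along each double line of $F$. We write $\partial$, $\partial_a$, $\partial_{\bar a}$ for the corresponding derivatives. A class or a logarithmic form $\theta$ on $L\setminus S$ specialises at $a$ to $\theta(a)+\sigma_{\bar a}\Res_a\theta$, which defines its value $\theta(a)$. With this convention, the value of $\{1-t/b\}$ at $a$ is $\lambda_{ab}$ for all $a,b\in S$.

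\begin{lemma}\label{Lem:Meridian}
There is $G\in\cG(L\setminus S)$ such that $X=GxG^{-1}$ satisfies
\begin{equation}\label{Eq:X}
X=x+\sum_{b\in S}\{1-t/b\}\,\eps_b\,[X(b),Z_b],\qquad\text{where } Z_b=H_bX(\bar b)H_b^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
We order $S$ and look for $G$ in the form $\prod_b\exp(\{1-t/b\}\eps_bY_b)$, where the $Y_b$ are Lie elements with coefficients in $\cK_*(K)$. Let $G_a$ be the value at $a$ of the product of the factors with $b<a$. At $a$ we have $(\partial_{\bar a}G)G^{-1}=\eps_aG_aY_aG_a^{-1}$. The equations $G_aY_aG_a^{-1}=-Z_a$ can be solved by induction on the length of words. They give $\Res_aX=\eps_a[X(a),Z_a]$. Since $X(0)=x$, and since a class on $L\setminus S$ is determined by its residues and its value at $0$, this yields \eqref{Eq:X}.
\end{proof}

We define a square matrix $W$, indexed by $S$, by
\begin{equation}\label{Eq:W}
W_{ab}=\eps_a\big(\lambda_{ab}Z_a-\lambda_{\bar ab}X(a)H_a\big).
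\end{equation}
Equation \eqref{Eq:X} plays the role of the Wirtinger relations of a knot diagram, and $1+W$ that of the Alexander matrix.

\subsection{Computation of the torsion}
\begin{proposition}\label{Prop:Nodal}
There are an adapted torsor $P$ on $V$ and an equivalence $C(V,P)\to N(x,y)$ whose torsion is $\pm E(\tr\log(1+W))$.
\end{proposition}
\begin{proof}
We write $P_0$ also for its pull-backs. The divisor $F$ has normal crossings and cuts $V$ into three strata $V^0,V^1,V^2$. Here $V^0=\SL_2\setminus F$, the stratum $V^1$ is the product of $L\setminus S$ with the punctured line of coordinate $z-h(t)$, and $V^2$ consists of one twice punctured line over each node. We set
\[\omega=\{z-h(t)\},\qquad \omega_a=\{z-h(a)\},\qquad \Theta=\omega X.\]
The Steinberg relation gives $(\omega_a-\eps_a)(\omega_{\bar a}-\eps_a)=0$, that is,
\begin{equation}\label{Eq:Steinberg}
\omega_a\omega_{\bar a}=(\omega_a-\omega_{\bar a})\eps_a.
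\end{equation}

\emph{Step $1$: the torsor.} Along $F$ we have $(\partial+\Theta)^2=0$, as $\omega^2=0$. Along a double line, let $\Theta_a,\Theta_{\bar a}$ be the specialisations of $\Theta$ on the two branches, both written in the frame $e(a)$. Equations \eqref{Eq:X} and \eqref{Eq:Steinberg}, together with $\eps_a^2=0$, give
\[\Theta_a\Theta_{\bar a}+\Theta_{\bar a}\Theta_a=(\omega_a-\omega_{\bar a})\,\eps_a[X(a),Z_a]=-\partial_{\bar a}\Theta_a-\partial_a\Theta_{\bar a}.\]
This says that the operators $\partial_a+\Theta_a$ and $\partial_{\bar a}+\Theta_{\bar a}$ anticommute.

For $U\subset V$ open, let $P(U)$ be the set of sections $g$ of $P_0$ over $U\setminus F$ whose specialisation along $F$ satisfies $(\partial+\Theta)g=0$. The quotient $g^{-1}g'$ of two such sections has no residue, so it lies in $\cG(U)$. To see that $P$ is a torsor, we construct a section near a given point of $F\cap V$, by induction on the length.

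Suppose that $\Theta'=-(\partial g)g^{-1}$ agrees with $\Theta$ in lengths less than $j$, and let $\eta$ be the part of length $j$ of $\Theta'-\Theta$. The operator $\partial+\Theta'=g\partial g^{-1}$ has square zero, and its two specialisations along a double line anticommute. Comparing with the same identities for $\Theta$, we get $\partial\eta=0$ and $\partial_{\bar a}\eta_a+\partial_a\eta_{\bar a}=0$. So $\eta$ does not involve $\sigma$, and has total residue zero along the double lines. It is also unramified on $V^1$. It is thus a cocycle of the Gersten complex, hence locally the residue of some $\beta\in\cK_{2j}(U\setminus F)\otimes\fl_j$. Replacing $g$ with $g\exp(\beta)$ completes the induction.

At the generic point of $L$, we take as parameters an equation $s_1$ of $F$ and a lift $s_2$ of $z-h(t)$. We lift $G$ and the frame $e$ to the local ring. Then $G$ is a section of $P$ over $s_1\ne 0$, and $G\exp(-\{s_1,s_2\}x)$ is a section over $s_2\ne 0$. Moreover, $P$ reduces to $P_0$ modulo $x$. Hence $P$ is adapted.

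\smallskip

\emph{Step $2$: descent to $B$.} On $V$ we have the residue sequence
\[0\to\Omega_V\to\cF^0\to\cF^1\to\cF^2\to 0.\]
Here $\cF^0=\Omega_V(\log F)$, the sheaf $\cF^1$ consists of the forms on the normalisation of $F$ with logarithmic poles over the double lines, and $\cF^2=\Omega_{V^2}$. By Lemma~\ref{Lem:Cech}, the map from $C(V,P)$ to the twisted \v{C}ech complex of $\cF^\bullet$ is a simple equivalence.

By construction, $P=P_0$ on $V^0$. Specialising and setting all variables $\sigma$ to zero, we also get isomorphisms $P\simeq P_0$ on $V^1$ and on $V^2$. As the sections of $P$ have logarithmic poles, this identifies $(\cF^i)^P$ with $(\cF^i)^{P_0}$. The residue maps are then given by the operators $g\partial g^{-1}$, that is, by
\[\xi\longmapsto(\partial+\Theta)\xi\big|_{\sigma=0},\qquad
\theta\longmapsto\sum_{a\in S}(\partial_{\bar a}+\Theta_{\bar a})\theta_a\big|_{\sigma_a=\sigma_{\bar a}=0},\]
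where $\theta_a$ is the specialisation of $\theta$ on the branch $a$. By \eqref{Eq:Steinberg}, these formulas define a complex of sheaves on $B$, whose terms are the twists by $P_0$ of
\[\cS^0=\Omega_B(\log\Gamma),\quad
\cS^1=\Omega_L(\log S)\oplus\omega\,\Omega_L(\log S),\quad
\cS^2=\bigoplus_{\{a,\bar a\}}(\Lambda\oplus\omega_a\Lambda\oplus\omega_{\bar a}\Lambda).\]
Let $C(\cS)$ be its \v{C}ech complex for the covering $\{p\ne 0\},\{q\neq 0\}$. We choose the covering of $V$ to refine the preimage of this one. Pull-back then maps $C(\cS)$ to the twisted \v{C}ech complex of $\cF^\bullet$.

We claim that this map is a simple equivalence. By Lemma~\ref{Lem:Torsion}\eqref{T:Add}, we can treat each $i$ separately. Consider
\[C(B,(\cS^i)^{P_0})\longrightarrow C(V,(\cF^i)^P)\longrightarrow C(V^i,P)=C(V^i,P_0).\]
The second map is simple by Lemma~\ref{Lem:Cech}(3), and the two simple structures on its target agree by Lemma~\ref{Lem:Cech}(1). The composition is induced by $\cS^i\to\pi_*\Omega_{V^i}$, followed by a refinement. That morphism is an equivalence on affine open subsets, by the K\"unneth formula. So the composition is simple, and the claim follows.

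\smallskip

\emph{Step $3$: the matrix.} Let $\cW\subset\cS$ be the subcomplex formed by the forms $\omega\theta\in\cS^1$ with $\theta(0)=0$ and by the summands $\omega_a\Lambda\subset\cS^2$. By \eqref{Eq:Steinberg}, its residue map is
\[\omega\theta\longmapsto-\sum_{a\in S}\omega_a\Big(\Res_a\theta+\eps_a\big(Z_a\theta(a)-X(a)H_a\theta(\bar a)\big)\Big),\]
where the coefficient of $\omega_a$ is written in the frame $e(a)$. The forms $d\log(1-t/b)$ give a basis of the cohomology of $L\setminus S$ relative to the point $0$. By Lemma~\ref{Lem:Torsion}\eqref{T:Add} and \eqref{T:Closed}, the complex $C(\cW)$ is therefore simply equivalent to its subcomplex with basis $\omega\{1-t/b\}$ and $\omega_a$, for $a,b\in S$. Up to sign, this subcomplex is the cone of the matrix $1+W$. Hence $C(\cW)$ is acyclic, and the projection $C(\cS)\to C(\cS/\cW)$ is an equivalence with torsion $\pm E(\tr\log(1+W))$.

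The quotient $\cS/\cW$ is the ordinary residue resolution of $\Omega_B$, twisted by $P_0$, together with one further term $\omega A$ at the point $\rho(0)$. So $C(\cS/\cW)$ is simply equivalent to the total complex of
\[C(B,P_0)\longrightarrow\omega A,\qquad \xi\longmapsto\omega\,x\,\xi(1,0),\]
where the value is taken in the frame $e_p$. This complex is defined over $k$, and Lemma~\ref{Lem:Constant} applies to it with $\gamma$ the inclusion. We have $De_0=\pm\omega x\pm\{p,q\}y$, so it is simply equivalent to $N(x,y)$.
\end{proof}

\begin{corollary}\label{Cor:Obstruction}
Let $L$ be a nodal line over $K$, and let $L_0$ be a line defined over $k$. Assume that $L\times\A^n$ and $L_0\times\A^n$ are equivalent in $\SL_2\times\A^n$ over $K$. Then there is $f\in\bigoplus_{j\ge 3}H^{2j-2}(\Lambda)\otimes\fl_j$ such that
\[\tr\log(1+W)=\pm\tr\log(1+\delta_yf)\qquad\text{in }\ \bigoplus_{j\ge 2}H^{2j}(\Lambda)\otimes R_{\natural,j}.\]
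\end{corollary}
\begin{proof}
We pull back the torsor of Proposition~\ref{Prop:Nodal} to $V\times\A^n$. It stays adapted, and by Lemma~\ref{Lem:Cech}(3) its complex changes by a simple equivalence. We transport it to the complement of $L_0\times\A^n$ and apply Proposition~\ref{Prop:Constant}. This gives an equivalence $N(x,y+f)\to N(x,y)$ with torsion $\pm E(\tr\log(1+W))$.

In the other direction, there is the isomorphism $N(x,y)\to N(x,y+f)$ given by
\[e_0\mapsto e_0,\qquad e_1\mapsto e_1+e_2\,\delta_xf,\qquad e_2\mapsto e_2(1+\delta_yf).\]
Its torsion is $\pm E(\tr\log(1+\delta_yf))$. The sum of the two torsions is zero by Lemma~\ref{Lem:Torsion}\eqref{T:Comp} and \eqref{T:Rigid}. All coefficients are closed forms, so the result follows.
\end{proof}

\section{The divergence in depth three}\label{Sec:Div}
The \emph{depth} of a word is its number of letters $x$. The linear term on the right-hand side of Corollary~\ref{Cor:Obstruction} is the \emph{divergence}
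\[\Div\colon\fl\to R_\natural,\qquad \Div f=\tr(\delta_yf),\]
which is familiar from the Kashiwara--Vergne problem \cite{AT}. From $\delta_y[y,f]=y\,\delta_yf-f$ we get
\begin{equation}\label{Eq:Div}
\Div[y,f]=-\tr\big((\delta_xf)\,x\big).
\end{equation}
In particular $\Div(\mathrm{ad}_y^{j}x)=-\tr(y^{j-1}x)$, so the divergence is injective on the elements of depth $1$ and length at least $2$.

In depth $3$, we identify the word $y^{i_0}xy^{i_1}xy^{i_2}xy^{i_3}$ with the monomial $y_0^{i_0}y_1^{i_1}y_2^{i_2}y_3^{i_3}$. Cyclic words of depth $3$ then become polynomials in $y_0,y_1,y_2$, modulo cyclic permutations of the variables.

\begin{proposition}\label{Prop:Div}
There are integers $n_1,n_2,n_3$ such that
\[\Delta=(n_1y_0+n_2y_1+n_3y_2)^{20}+(n_3y_0+n_2y_1+n_1y_2)^{20}\in R_\natural\]
is not in the image of the divergence.
\end{proposition}

The first half of the proof is a dimension count known from the double shuffle equations in depth $3$ \cite{Goncharov,IKZ}.

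\begin{proof}
Let $\mathcal C$ be the space of cyclic words with three letters $x$ and twenty letters $y$. It has dimension $\frac1{23}\binom{23}{3}=77$. By Witt's formula, the Lie elements with three letters $x$ and twenty-one letters $y$ form a space of dimension $\frac1{24}\big(\binom{24}{3}-8\big)=84$. Let $I\subset\mathcal C$ be its image under the divergence. The elements $\Delta$ span the subspace $\mathcal C^+\subset\mathcal C$ of symmetric polynomials. It therefore suffices to prove that
\[I\ne\mathcal C\qquad\text{and}\qquad I+\mathcal C^+=\mathcal C.\]

Put $s_i=y_{i-1}-y_i$ for $i\in\Z/4$, so that $s_0+s_1+s_2+s_3=0$. Let $\mathcal P_d$ be the space of forms of degree $d$ in the $s_i$. It carries two actions of $S_4$: the group $S_4^y$ permutes the $y_i$, and $S_4^s$ permutes the $s_i$. The product $(\mathrm{ad}_y^{a}x)(\mathrm{ad}_y^{b}x)(\mathrm{ad}_y^{c}x)$ corresponds to $s_1^as_2^bs_3^c$, and the Lie elements of depth $3$ are spanned by the triple brackets of the $\mathrm{ad}_y^ax$. Hence $f\in\mathcal P_d$ is a Lie element if and only if it is invariant under $s_1\leftrightarrow s_3$ and its sum over the cyclic permutations of $s_1,s_2,s_3$ is zero. For such $f$, equation \eqref{Eq:Div} reads
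\begin{equation}\label{Eq:Div3}
\Div[y,f]=-f(y_0,y_1,y_2,0).
\end{equation}

\emph{We have $I\neq\mathcal C$.} In even degree, the dihedral subgroups of order $8$ of $S_4^y$ and $S_4^s$ that preserve the square $\Z/4$ act in the same way. Their invariants of even degree are the polynomials in $\xi^2+\eta^2$, $\xi^2\eta^2$ and $(s_0+s_2)^2$, where $\xi=s_0-s_2$ and $\eta=s_1-s_3$. In degree $20$ they form a space of dimension $11+9+7+5+3+1=36$. The invariants of each of the two groups $S_4$ are freely generated in degrees $2,3,4$, so they have dimension $14$ in degree $20$.

The dihedral invariants $f\in\mathcal P_{20}$ whose averages under $S_4^s$ and $S_4^y$ both vanish thus form a space of dimension at least $36-28=8$. For a dihedral invariant, the average over $S_4$ equals the average over a subgroup of order $3$. So these $f$ are Lie elements, and $\Div[y,f]=0$ by \eqref{Eq:Div3}. As $f\mapsto[y,f]=-s_0f$ is injective, we get $\dim I\le 84-8<77$.

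\emph{We have $I+\mathcal C^+=\mathcal C$.} Let $\phi$ be a linear form on $\mathcal C$ that kills $I+\mathcal C^+$. Setting $y_3=0$, we view it as a linear form on $\mathcal P_{20}$. It is alternating in $y_0,y_1,y_2$, and it kills the Lie elements by \eqref{Eq:Div3}. The permutation $\iota=(y_0\,y_3)(y_1\,y_2)$ acts on $\mathcal P_{20}$ as $s_1\leftrightarrow s_3$. If $c$ is the cyclic permutation of $s_1,s_2,s_3$, then the image of $(1+\iota)(2-c-c^2)$ consists of Lie elements. So $\psi=\phi\circ(1+\iota)$ is invariant under all permutations of $s_1,s_2,s_3$.

The transposition $(y_1\,y_2)$ commutes with $\iota$, so it changes the sign of $\psi$. The same then holds for $\theta=(y_0\,y_3)$, which acts by
\[\theta\colon(s_0,s_1,s_2,s_3)\mapsto(-s_0,\ s_1+s_0,\ s_2,\ s_3+s_0).\]
The product of $\theta$ with $c\theta c^{-1}$ preserves $\psi$. It is a transvection $\exp(s_0\partial_v)$, where $\partial_v\neq 0$ is a constant vector field with $\partial_vs_0=0$. Hence $\psi$ vanishes on $s_0\partial_v\mathcal P_{20}=s_0\mathcal P_{19}$. But $\theta$ is the identity modulo $s_0$, so $\psi=\psi\circ\theta=-\psi$, and $\psi=0$.

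Thus $\iota$ changes the sign of $\phi$. So does the product of $\iota$ with the cycle $(y_0\,y_1\,y_2)$. This product has order $3$, whence $\phi=0$.
\end{proof}

\section{Examples of non-equivalent lines and the proofs of Theorems~\ref{Thm:Main}, \ref{Thm:Moduli} and~\ref{Thm:Groups}}\label{Sec:Proofs}
\subsection{Construction of the lines}
We fix $n_1,n_2,n_3$ as in Proposition~\ref{Prop:Div}. We take $46r$ elements that are algebraically independent over $\Q$, divided into $r$ \emph{blocks}. The elements of the $l$-th block are written
\[u_1,u_2,u_3,\quad v_1,v_2,v_3,\quad \xi_1,\dots,\xi_{20},\quad\eta_1,\dots,\eta_{20},\]
the index $l$ being omitted. For this block and $i=1,2,3$, we set
\[a_i=3l+i,\qquad\bar a_i=a_{i+1}+v_i,\]
where the subscripts are read modulo $3$.

\begin{lemma}\label{Lem:Lines}
Over the algebraic closure of the field generated by these $46r$ elements, there is a nodal line $L\subset\SL_2$ with the following properties.
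\begin{enumerate}
\item For each block, $a_i$ and $\bar a_i$ are the two branches of a node, with $\rho'(a_i)=(1,0)$, $\rho'(\bar a_i)=(0,1)$ and $h(a_i)-h(\bar a_i)=u_i$. At all other nodes, $h(a)-h(\bar a)=\pm1$.
\item The roots of $p$ are simple. They include all the $a_i+\xi_j$, and $q(a_i+\xi_j)\in\Q^*\eta_j^{n_i}$. At all other roots of $p$, the value of $q$ lies in $\Q^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prescribe the value $1$ for $p$ at $0$, $a_i$, $\bar a_i$, and the value $0$ at $a_i+\xi_j$. We prescribe the derivative $0$ at $\bar a_i$, and the derivative $1$ at the other points just listed. By Bertini's theorem, a general such polynomial $p$ of large degree has simple roots.

Let $\Sigma$ consist of $0$, of all $a_i,\bar a_i$ and of the roots of $p$. We prescribe $q$ and $q'$ on $\Sigma$ in accordance with (1) and (2), with $q(0)=0$, with $q(a_i)=q(\bar a_i)=a_i$, and with distinct values at the roots of $p$. We take $q$ general of large degree with these data. Its values and derivatives at any three points outside $\Sigma$ are then independent parameters.

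The critical points of $p$, and the points $t$ with $p(t)\in p(\Sigma)$, are finite in number. So $\rho=(p,q)$ is an immersion that identifies no point of $\Sigma$ with a point outside $\Sigma$. The pairs, and the triples, of distinct points in a common fibre of $p$ form curves. Outside $\Sigma$, a triple point of $\rho$ imposes two conditions on $q$. So does a tangency of two branches, except at the finitely many pairs of critical points of $p$, where it imposes one. Hence the image of $\rho$ has only ordinary nodes. It avoids the origin by (2).

We finally choose $h$ by interpolation. The map $(\rho,h)\colon\A^1\to\Gamma\times\A^1\subset\SL_2$ is finite, injective and immersive, so it is a closed embedding.
\end{proof}

\subsection{Evaluation of the obstruction}
Let $K$ be an algebraically closed field of finite transcendence degree that contains the $46r$ elements. We complete them to a transcendence basis $\mathcal B$ of $K$ over $\Q$. Let $\Xi$ be the $\Q$-vector space with basis $\mathcal B$. We give it a total order such that $\xi_j>v_i>0$ in each block. Let $\nu\colon K^*\to\Xi$ be any extension of the corresponding monomial valuation of $\overline\Q(\mathcal B)$.

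Let $k\subset K$ be an algebraically closed subfield, and put $\Xi'=\nu(k^*)$. We write $[c]$ for the class of $\nu(c)$ in $\Xi/\Xi'$.

\begin{lemma}\label{Lem:Valuation}
We have $\dim\Xi'=\trdeg_\Q k$. There are a field $k'$ and a homomorphism of graded rings
\[\chi\colon H^*(\Omega^*_{K/k})\to k'\otimes{\textstyle\bigwedge}(\Xi/\Xi')\]
such that $\chi(d\log c)=[c]$ for all $c\in K^*$.
\end{lemma}
\begin{proof}
Abhyankar's inequality gives $\dim\Xi'\le\trdeg_\Q k$ and $\dim\Xi/\Xi'\le\trdeg_kK$. The sum of these two inequalities is an equality, so both are equalities. Choose elements $z_i\in K$ whose values form a basis of $\Xi$, such that those lying in $k$ give a basis of $\Xi'$. They form a transcendence basis.

Consider the field of Hahn series $\mathbb K=\overline\Q((T^\Xi))$ and its subfield $k'=\overline\Q((T^{\Xi'}))$, which are both algebraically closed. The embedding $z_i\mapsto T^{\nu(z_i)}$ extends to an embedding $K\to\mathbb K$ that preserves the valuation, since all extensions of a valuation to an algebraic closure are conjugate. It maps $k$ into $k'$.

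The termwise derivation $T^\gamma\mapsto T^\gamma\otimes(\gamma\bmod\Xi')$ makes $\mathbb K\otimes\bigwedge(\Xi/\Xi')$ a differential graded algebra, to which $\Omega^*_{K/k}$ maps. The terms with exponent $\gamma\notin\Xi'$ form an exact Koszul complex, so its cohomology is $k'\otimes\bigwedge(\Xi/\Xi')$. Finally, each $c\in K^*$ is a constant multiple of $T^{\nu(c)}(1+c')$ with $\nu(c')>0$. The form $d\log(1+c')$ is exact, because $\log(1+c')$ exists in $\mathbb K$.
\end{proof}

\begin{proposition}\label{Prop:Final}
Let $L$ be a line given by Lemma~$\ref{Lem:Lines}$. Assume that $L\times\A^n$ is equivalent over $K$ to $L_0\times\A^n$, for some line $L_0$ defined over $k$. Then the element
\[\Phi=\sum_{\mathrm{blocks}}\ \prod_{i=1}^3[u_i][v_i]\prod_{j=1}^{20}[\xi_j][\eta_j]\ \in\ {\textstyle\bigwedge^{46}}(\Xi/\Xi')\]
is zero.
\end{proposition}
\begin{proof}
We apply $\chi$ to the identity of Corollary~\ref{Cor:Obstruction}, and keep the same letters for the images. The rows of $W$ vanish outside the set $S_0$ of all $a_i,\bar a_i$, since $\eps_a=0$ there. To compute traces, we can therefore restrict $W$ to $S_0$.

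Let $a\mapsto a^*$ be the involution of $S_0$ that exchanges $\bar a_i$ and $a_{i+1}$, and put $\mu_a=[v_i]$ for these two elements. For $a,b\in S_0$, we have $\lambda_{ab}=\mu_b$ if $b=a^*$, and $\lambda_{ab}=0$ otherwise. By \eqref{Eq:W}, the entry $W_{ab}$ vanishes unless $b=a^*$ or $b=(\bar a)^*$, and it is always a multiple of $\mu_b$. By \eqref{Eq:X}, the element $X(a)-x$ is a multiple of $\mu_a$.

The trace of a power of $W$ is a sum over closed walks in $S_0$. A walk that contains a step $a\to a^*$ contributes zero, as this step and the previous one both have the factor $\mu_a$. The permutation $a\mapsto(\bar a)^*$ has two cycles in each block, namely $a_1\to a_2\to a_3$ and $\bar a_3\to\bar a_2\to\bar a_1$. Writing $H_i=H_{a_i}$, the corresponding entries are
\[W_{a_ia_{i+1}}=-[u_i][v_i]\,X(a_i)H_i,\qquad W_{\bar a_i\bar a_{i-1}}=-[u_i][v_{i-1}]\,X(\bar a_i)H_i^{-1}.\]
Both cycles produce the factor $\Pi=\prod_i[u_i][v_i]$, because a cyclic permutation of three elements is even. So each cycle can be run through only once, and each $X(a)$ can be replaced with $x$. We find
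\[\tr\log(1+W)=-\sum_{\mathrm{blocks}}\Pi\cdot\tr\big(xH_1xH_2xH_3+xH_3^{-1}xH_2^{-1}xH_1^{-1}\big).\]
By Lemma~\ref{Lem:Lines}(2) and the choice of the order, we have
\[\kappa_{a_i}=-n_i\kappa+n_{i+1}[v_i]\sum_j[\eta_j],\qquad\text{where }\kappa=\sum_j[\xi_j][\eta_j].\]
The second term is killed by $\Pi$, so we can replace $H_i$ with $\exp(-n_i\kappa y)$. Moreover $\kappa^{20}/20!=\prod_j[\xi_j][\eta_j]$. Consequently $\tr\log(1+W)$ has pure depth $3$, and its component with twenty letters $y$ is $-\Phi\otimes\Delta$.

We now write $f=f_1+f_2+\cdots$ according to the depth. The part of depth $1$ of $\tr\log(1+\delta_yf)$ is $\Div f_1$. It vanishes, so $f_1=0$. The part of depth $3$ is then $\Div f_3$. Hence $\Phi\otimes\Delta$ is a divergence, and Proposition~\ref{Prop:Div} forces $\Phi=0$.
\end{proof}

An automorphism of $\SL_2\times\A^n$ involves only finitely many coefficients. In the next two proofs we can thus choose $K$ so that a given automorphism is defined over $K$.

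\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$]
We partition a transcendence basis of $\C$ over $\Q$ into sets $\mathcal B_i$ of $46$ elements. Lemma~\ref{Lem:Lines}, with $r=1$, gives a line $L_i$ defined over the algebraic closure $k_i$ of $\Q(\mathcal B_i)$. Suppose that $L_i\times\A^n$ is equivalent to $L_0\times\A^n$, where $L_0$ is defined over $k_j$ for some $j\ne i$. This covers both $L_0=L_j$ and the standard line. We take $k=k_j$ and $\mathcal B\supset\mathcal B_i\cup\mathcal B_j$. Then $\Xi'$ is spanned by $\mathcal B_j$, so $\Phi\ne0$. This contradicts Proposition~\ref{Prop:Final}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Moduli}$]
We take the line of Lemma~\ref{Lem:Lines} with $r$ blocks. By Lemma~\ref{Lem:Valuation} and Proposition~\ref{Prop:Final}, it suffices to show that $\Phi\ne0$ whenever $\dim\Xi'<r$. For this we may extend the scalars of $\Xi$ to $\overline\Q$.

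The subspaces $\Xi'\subset\Xi$ of a given dimension for which $\Phi=0$ form a closed subset of a Grassmannian. This subset is stable under the torus of diagonal matrices having determinant $1$ on each block. If it is not empty, it contains a fixed point. The weights of the torus on $\Xi$ are distinct, so this fixed point is spanned by elements of $\mathcal B$. It must then contain an element of each block, so its dimension is at least $r$.
\end{proof}

\subsection{Lines in algebraic groups}
\begin{proof}[Proof of Theorem~$\ref{Thm:Groups}$]
A non-solvable group has $\pi_3\neq 0$, so it is not the product of a torus with $\A^3$. By the theorem of \cite{FvS} recalled in the introduction, it remains to find non-equivalent lines in $T\times\SL_2$ and $T\times\PSL_2$, where $T$ is a torus. Every invertible function on $\SL_2$ or $\PSL_2$ is constant, so automorphisms permute the fibres of the projection to $T$. We can thus assume that $T$ is trivial. The case of $\SL_2$ is Theorem~\ref{Thm:Main}.

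The group generated by all actions of the additive group on $\SL_2$ is transitive on the six-dimensional variety of pairs of distinct points \cite[Theorem~0.1]{AFKKZ}. Kleiman's transversality theorem holds for this action \cite[Theorem~1.15]{AFKKZ}. Hence the surface of pairs of distinct points of a line can be moved off the threefold of pairs $(g,-g)$. Replacing the lines of Theorem~\ref{Thm:Main} with equivalent ones, we may assume that $L_i\cap(-L_i)=\emptyset$. Their images in $\PSL_2$ are then lines. An automorphism of $\PSL_2$ that sends the image of $L_i$ onto that of $L_j$ lifts to the universal covering $\SL_2$, where it sends $L_i$ onto $\pm L_j$. So $i=j$.
\end{proof}

For a line defined over $\overline\Q$, the left-hand side of Corollary~\ref{Cor:Obstruction} is zero. This leaves the following problem.

\begin{question}
Is every line in $\SL_2$ that is defined over $\overline\Q$ equivalent to the standard line?
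\end{question}

\begin{thebibliography}{99}
\bibitem{AM} S.~S.~Abhyankar, T.~T.~Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. 276 (1975), 148--166.
\bibitem{AT} A.~Alekseev, C.~Torossian, \emph{The Kashiwara--Vergne conjecture and Drinfeld's associators}, Ann. of Math. 175 (2012), 415--463.
\bibitem{AFKKZ} I.~Arzhantsev, H.~Flenner, S.~Kaliman, F.~Kutzschebauch, M.~Zaidenberg, \emph{Flexible varieties and automorphism groups}, Duke Math. J. 162 (2013), 767--823.
\bibitem{BvS} J.~Blanc, I.~van Santen, \emph{Embeddings of affine spaces into quadrics}, arXiv:1702.00779.
\bibitem{Deligne} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem{Fedorov} T.~Fedorov, \emph{Zero-cycles and inequivalent embeddings of smooth affine varieties into affine space}, arXiv:2612.48752.
\bibitem{FvS} P.~Feller, I.~van Santen, \emph{Uniqueness of embeddings of the affine line into algebraic groups}, arXiv:1609.02113.
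\bibitem{FD} A.~S.~Frolov, I.~S.~Dorofeev, \emph{On the motivic approach to the Abhyankar rectifiability problem and concrete rectifications}, arXiv:2610.38474.
\bibitem{Goncharov} A.~B.~Goncharov, \emph{Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. 5 (1998), 497--516.
\bibitem{IKZ} K.~Ihara, M.~Kaneko, D.~Zagier, \emph{Derivation and double shuffle relations for multiple zeta values}, Compos. Math. 142 (2006), 307--338.
\bibitem{Kaliman} S.~Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. 113 (1991), 325--334.
\bibitem{Kraft} H.~Kraft, \emph{Challenging problems on affine $n$-space}, S\'eminaire Bourbaki, Exp.~802, Ast\'erisque 237 (1996), 295--317.
\bibitem{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966), 358--426.
\bibitem{Mumford} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969), 195--204.
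\bibitem{OpenAI} OpenAI, \emph{An explicit noncoordinate polynomial with affine three-space zero fibre}, preprint (2026), \texttt{github.com/openai/math}.
\bibitem{Rost} M.~Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996), 319--393.
\bibitem{Srinivas} V.~Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. 289 (1991), 125--132.
\bibitem{Stampfli} I.~Stampfli, \emph{Algebraic embeddings of $\C$ into $\SL_n(\C)$}, arXiv:1505.03735.
\bibitem{Suzuki} M.~Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\C^2$}, J. Math. Soc. Japan 26 (1974), 241--257.
\bibitem{Tate} J.~Tate, \emph{Residues of differentials on curves}, Ann. Sci. \'Ecole Norm. Sup. 1 (1968), 149--159.
\bibitem{Watanabe} T.~Watanabe, \emph{Configuration space integral for long $n$-knots, the Alexander polynomial and knot space cohomology}, arXiv:math/0609742.
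\bibitem{WW} M.~Wendt, T.~Wittich, \emph{Algebraic knots and their universal $K_2^{MW}$-coverings}, arXiv:2607.17716.
\end{thebibliography}

\end{document}
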